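# The generalized $p$-form Maxwell theory as the universal continuum limit of compact lattice gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compact $U(1)$ lattice gauge fields of rank $p$ on a closed Riemannian manifold of dimension $n<2p+2$. The action may be any local, even and stable function of the field strength whose quadratic part approximates the Maxwell action. The lattice fields are shown to converge in law, in the optimal range of Sobolev spaces, to the generalized Maxwell theory of Cheeger–Simons differential characters, with all flux and torsion sectors. This derives Kelnhofer's formula for vacuum expectation values from finite-dimensional integrals and extends it to a universality class of non-convex actions. For $n\ge 2p+2$ monopoles persist. In codimension two we determine the universal power law of the Wilson operators and the limit of their renormalized correlations. The results apply in particular to Wilson's action in three dimensions.

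## 1. Introduction

An abelian gauge field of rank $p$ on a closed manifold $M$ carries more information than its field strength. It also has flat holonomies and a characteristic class in $H^{p+1}(M;\mathbb Z)$, which may be torsion. The differential characters of Cheeger and Simons [1] combine these data in one group.

Kelnhofer [2] proposed a functional integral for such fields and evaluated it for the quadratic Maxwell action. By his Theorem 4.5, the vacuum expectation value (VEV) of an observable is a Gaussian integral over coexact forms, followed by an average over a torus and a sum over characteristic classes. For the Wilson operator of a bounding cycle $\Sigma$ he obtained

$$\frac{\Theta(\Sigma)}{\Theta}\,\exp\big(-2\pi^2\langle J_\Sigma,GJ_\Sigma\rangle\big).\tag{1.1}$$

The first factor is a quotient of Riemann theta functions, $J_\Sigma$ is the current of $\Sigma$, and $G$ is the Green's operator. The derivation starts from a formal volume form, and the meaning of the divergent exponent in (1.1) is left open. Later continuum treatments include [3,4]. The construction of the Gaussian factor as a measure is standard [5].

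On a lattice the gauge group is compact, so the functional integral exists without gauge fixing. However, the action is then periodic and non-convex, and monopoles destroy the division into topological sectors. One has to ask whether the theory of [2] is recovered as the mesh tends to zero.

In flat three-space, Gross [6] proved convergence to the free electromagnetic field for the Villain action. For Wilson's action and related plaquette actions he obtained convergence on the electric sector. Driver [7] treated the current sector in four dimensions. Chevyrev, Qu and Shen [8] proved universality of the Langevin dynamics on the three-torus. Universality of the measure is known in two dimensions, also for non-abelian groups [9–11], and simplicial approximations of quantum fields on manifolds go back to [12].

We answer the question for every closed oriented manifold and all $n<2p+2$. The limit holds for the entire gauge invariant field, including its flat holonomies and its characteristic class. The action may couple different cells with coefficients of either sign. For $n=p+2\ge3$ we also give (1.1) a precise meaning. At mesh $a$, an embedded bounding cycle has VEV $a^{\pi\operatorname{Vol}(\Sigma)+o(1)}$, and the correlations of disjoint cycles converge after their self-energies are removed.

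The proof has three parts:

1. Stability of the action yields a uniformly convex minorant which agrees with it on small fields. This excludes large fields and monopoles.
2. Each sector is translated to the trivial one. The non-quadratic terms are then controlled with a relative error independent of the number of cells.
3. The resulting Gaussian expressions are compared with the continuum by means of Whitney forms.

The closest precedent for the first part is the work of Newman and Wu [13] on the XY model. They pass to a convex model using contour estimates based on Ginibre's inequality. Our argument needs neither correlation inequalities nor reflection positivity. The use of imaginary translations comes from McBryan and Spencer [14].

We treat normalized expectation values and the topological factor of the partition function, but not its determinant prefactor. Four-dimensional electrodynamics lies outside our range.

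Section 2 introduces the models. Section 3 describes the lattice configuration space, and section 4 evaluates the functional integral at weak coupling. The continuum limit is proved in section 5. Section 6 deals with smooth homomorphisms and Wilson operators.

## 2. The framework – Differential characters and lattice actions

Let $M$ be a closed, connected, oriented Riemannian $n$-manifold, let $0\le p<n$, and put $\mathbb T=\mathbb R/\mathbb Z$. We write $\langle\,,\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm of forms. The projection onto exact forms is $P=dGd^*$.

### The continuum measure

A differential character is a homomorphism $\hat u:Z_p(M;\mathbb Z)\to\mathbb T$ whose value on a boundary $\partial\Sigma'$ is $\int_{\Sigma'}\delta_1(\hat u)$ modulo $1$, for a form $\delta_1(\hat u)$. By [1], $\delta_1$ maps onto the closed $(p+1)$-forms with integral periods. Its kernel is the compact group
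$$\mathcal F=H^p(M;\mathbb T)=\operatorname{Hom}(H_p(M;\mathbb Z),\mathbb T).$$
The characteristic class is denoted by $\delta_2(\hat u)$, and $j_2(B)$ is the character given by integrating a $p$-form $B$.

Let $\mathcal B$ be the group of characters with harmonic field strength. It is an extension of the lattice $\mathrm{Harm}^{p+1}_{\mathbb Z}$ of harmonic forms with integral periods by $\mathcal F$. Every character is uniquely $\hat u_0+j_2(\tau)$ with $\hat u_0\in\mathcal B$ and $\tau$ coexact. We complete the group of characters to
$$\mathcal X_s=\mathcal B\times\{\text{coexact $p$-forms of Sobolev class }H^{1-s}\}.$$
For an $L^2$ form $B$, the element $j_2(B)\in\mathcal X_s$ is defined by its harmonic and coexact parts whenever $dB\in H^{-s}$.

Let $\mu$ be the product of two probability measures. The first has density proportional to $e^{-\|\delta_1(\hat u_0)\|^2/2}$ with respect to Haar measure on $\mathcal B$. The second is the centred Gaussian measure on coexact forms with covariance $G$. By Weyl's law, $\mu$ lives on $\mathcal X_s$ exactly when $s>n/2$.

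Integration against $\mu$ is formula (4.28) of [2]. In particular, if $\rho_c$ is the harmonic representative of $c$, then

$$\mu(\delta_2=c)=\frac{e^{-\|\rho_c\|^2/2}}{\Theta\,|\mathrm{Tor}\,H^{p+1}(M;\mathbb Z)|},\qquad \Theta=\sum_{\rho\in\mathrm{Harm}^{p+1}_{\mathbb Z}}e^{-\|\rho\|^2/2}.\tag{2.1}$$

### Lattice actions

Let $K$ be a finite cell complex with $N$ oriented cells $f$ of dimension $p+1$. We identify $C^{p+1}(K;\mathbb R)$ with $\mathbb R^N$, with Euclidean norm $|\cdot|$, and put $\Box_r=\{|F|_\infty\le r\}$. We assume that the absolute row and column sums of the coboundary $\delta:C^{p+1}\to C^{p+2}$ are at most $D$.

A lattice gauge field is a cochain $u\in C^p(K;\mathbb T)$. Its field strength $F=F(u)$ is the representative of $\delta u$ in $(-\frac12,\frac12]^N$. The cochain $\delta F$ is integral, and $u$ is *monopole free* if $\delta F=0$.

**Definition 2.1.** An action $S=\sum_xS_x$ on $\mathbb R^N$ is *admissible*, with constants $D,\Lambda,\lambda>0$, if:

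1. each $S_x$ depends on a set of at most $D$ cells, and each cell belongs to at most $D$ of these sets;
2. each $S_x$ is even and $\mathbb Z^N$-periodic, with $S_x(0)=0$ and $\|S_x\|_{C^4}\le\Lambda$;
3. $S(F)\ge\lambda|F|^2$ on $\Box_{1/2}$.

It is *analytic* if, in addition, each $S_x$ extends holomorphically to the polydisc of radius $1/\Lambda$ about $0$ and is bounded there by $\Lambda$.

The lattice theory is the probability measure $\mathbb P$ proportional to $e^{-\beta S(F(u))}du$, where $du$ is Haar measure. Its expectation is $\mathbb E$. With $Q=\nabla^2S(0)$ we set
$$(F,F')_\beta=\beta\,F\cdot QF',\qquad\text{so that}\qquad 2\lambda\beta|F|^2\le\|F\|_\beta^2\le C\beta|F|^2 .$$
The space of exact cochains is $E=\delta C^p(K;\mathbb R)$.

### Discretizations of $M$

Let $K_a$, $a=2^{-j}$, be the iterated standard subdivisions of a smooth triangulation of $M$ [15], or the cubical lattices of spacing $a$ on $\mathbb R^n/\mathbb Z^n$. The cells have uniformly regular shapes and diameter comparable to $a$, so $N\asymp a^{-n}$.

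Let $R$ denote integration of forms over cells, and let $I$ be the Whitney interpolation of cochains. On cubes we use its tensor product version. The following properties are standard [15].

* **(I1)** $\delta R=Rd$, $dI=I\delta$ and $RI=\mathrm{id}$. If $F$ is a cocycle, the harmonic part of $IF$ has the same periods as $F$.
* **(I2)** For a $k$-cell $f$, the form $If$ is supported on the $n$-cells containing $f$, and $|If|\le Ca^{-k}$. For $k$-cochains, $\|IF\|^2\asymp a^{n-2k}|F|^2$.
* **(I3)** $|IR\omega-\omega|\le Ca\|\omega\|_{C^1(T)}$ in each $n$-cell $T$.

In section 6 we need one more property.

* **(I4)** Every $F\in E$ equals $\delta A$ for some $A$ with $\|IA\|\le C\|IF\|_{H^{-1}}$.

For triangulations there are projections onto the Whitney forms which commute with $d$ and are uniformly bounded in $L^2$ [16,17]. Applying them to $d^*GIF$ gives (I4). On cubical lattices it follows by Fourier series, taking for $A$ the solution of least norm.

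On $K_a$ we use the canonical scaling
$$\beta=a^{n-2p-2},\qquad\text{for which}\qquad\|F\|_\beta\asymp\|IF\|.\tag{2.2}$$

**Definition 2.2.** A family of actions on the $K_a$ is *consistent* if the actions are admissible with constants independent of $a$, each $S_x$ involves cells within distance $Ca$ of each other, and
$$|(R\omega,f)_\beta-\langle\omega,If\rangle|\le Ca^{n-p}\|\omega\|_{C^1(O_f)}$$
for all smooth $(p+1)$-forms $\omega$ and all $(p+1)$-cells $f$. Here $O_f$ is the $Ca$-neighbourhood of $f$.

Put $[\omega]^2=a^n\sum_f\|\omega\|^2_{C^1(O_f)}$. The Cauchy–Schwarz inequality and (I3) give

$$|(R\omega,F)_\beta-\langle\omega,IF\rangle|\le Ca[\omega]\,\|F\|_\beta,\qquad\|IR\omega-\omega\|\le Ca[\omega].\tag{2.3}$$

### Examples

1. Wilson's action $S=(2\pi)^{-2}\sum_f(1-\cos2\pi F_f)$ on cubical lattices is analytic and consistent.
2. On any $M$, put $\tilde F_f=(2\pi)^{-1}\sin2\pi F_f$ and
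$$S(F)=\tfrac12a^{2p+2-n}\|I\tilde F\|^2+\sum_f(1-\cos2\pi F_f)^2 .$$
This action is admissible and analytic by (I2). It has $(F,F')_\beta=\langle IF,IF'\rangle$, so it is consistent by (I2) and (I3).

The Manton and Villain actions are covered by Remark 4.3.

## 3. The structure of the lattice configuration space

We begin with an admissible action on an arbitrary complex $K$. Put $\kappa=\lambda/20$.

**Lemma 3.1.** *There is $\varepsilon_0=\varepsilon_0(D,\Lambda,\lambda)>0$ with the following property. For $0<\varepsilon\le\varepsilon_0$ there is an even function $U_\varepsilon$ on $\mathbb R^N$ such that $U_\varepsilon-\kappa|\cdot|^2$ is convex, $U_\varepsilon=S$ on $\Box_\varepsilon$, and*
$$S(F)\ge U_\varepsilon(F)+\kappa\operatorname{dist}(F,\Box_\varepsilon)^2\qquad(F\in\Box_{1/2}).\tag{3.1}$$

*Proof.* Let $\varepsilon_0\le\frac14$, $F_0\in\Box_\varepsilon$, $F\in\Box_{1/2}$ and $H=F-F_0$. By locality, $\nabla^2S(F_0+yH)-\nabla^2S(yH)$ has operator norm at most $C\varepsilon$ for all real $y$. Compare Taylor's formulae with integral remainder at $F_0$ and at $0$. Since $S(0)=0$ and $\nabla S(0)=0$, this gives
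$$S(F)-S(F_0)-\nabla S(F_0)\cdot H\ge S(H)-C\varepsilon|H|^2 .$$
As $|H_f|\le\frac34$, we have $\operatorname{dist}(H_f,\mathbb Z)\ge|H_f|/3$. Periodicity and stability yield $S(H)\ge\lambda|H|^2/9$. For small $\varepsilon_0$ the right side above is therefore at least $2\kappa|H|^2$. Define
$$U_\varepsilon(F)=\max_{F_0\in\Box_\varepsilon}\big\{S(F_0)+\nabla S(F_0)\cdot(F-F_0)+\kappa|F-F_0|^2\big\}.$$
The inequality just proved gives (3.1). The function $U_\varepsilon$ is even, and $U_\varepsilon-\kappa|\cdot|^2$ is a maximum of affine functions. For $F\in\Box_\varepsilon$, the choice $F_0=F$ shows $U_\varepsilon(F)\ge S(F)$. ∎

We use two facts about log-concave measures. First, marginals of log-concave functions are log-concave [18]. Second, let $\nu$ be a probability measure on a convex subset of $E$, with density proportional to $e^{-\beta U}$, where $U-\kappa|\cdot|^2$ is convex. Then $\nu$ is the image of the Gaussian measure of variance $(2\kappa\beta)^{-1}$ under a contraction [19]. Consequently

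$$\operatorname{Var}_\nu\phi\le\frac{\nu(|\nabla\phi|^2)}{2\kappa\beta},\qquad\nu\big(e^{\phi-\nu(\phi)}\big)\le\exp\frac{\operatorname{Lip}(\phi)^2}{4\kappa\beta}.\tag{3.2}$$

If $\nu$ is even, it follows that

$$\nu(|F_f|\ge r)\le2e^{-\kappa\beta r^2}.\tag{3.3}$$

The homomorphism $u\mapsto\delta u$ carries Haar measure to Haar measure on $\Gamma/\mathbb Z^N$, where $\Gamma=E+\mathbb Z^N$. The group $\Gamma$ is the disjoint union of the spaces $m+E$, with $m$ in the orthogonal projection $\mathcal L$ of $\mathbb Z^N$ to $E^\perp$. We give each of these spaces its Lebesgue measure. The law of $F$ then has density $e^{-\beta S}/\mathcal Z$ on $\Gamma\cap(-\frac12,\frac12]^N$, where $\mathcal Z$ is the normalization.

The monopole free sectors are labelled by $\mathcal L_0=\mathcal L\cap\ker\delta\cong H^{p+1}(K;\mathbb Z)/\mathrm{Tor}$. Let $\vartheta$ be a number such that

$$\sum_{m\in\mathcal L_0}e^{-\kappa\beta|m|^2/2}\le\vartheta .\tag{3.4}$$

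On the complexes $K_a$ it can be chosen independently of $a$. Indeed, the harmonic form $\rho$ with the periods of $m$ satisfies $\|\rho\|^2\le\|Im\|^2\le C\beta|m|^2$.

Fix $\varepsilon>0$ with $4\varepsilon\le\varepsilon_0$, $3D\varepsilon<1$ and $10\Lambda\varepsilon<1$. One more smallness condition, depending only on $D,\Lambda,\lambda$, is imposed in section 4. In the next proposition and in section 4, constants depend only on $D,\Lambda,\lambda,\vartheta$ and $\varepsilon$, and we assume

$$\beta\ge C_0\log(N+2)\tag{3.5}$$

with $C_0$ sufficiently large. Put $z=\int_{E\cap\Box_{4\varepsilon}}e^{-\beta S}\le\mathcal Z$.

**Proposition 3.2.** *Under (3.5), for all $m\in\mathcal L$,*
$$\int_{(m+E)\cap\Box_{1/2}}e^{-\beta S}\le2z\,e^{-\kappa\beta|m|^2},\qquad\int_{\Gamma\cap\Box_{1/2}\setminus\Box_{2\varepsilon}}e^{-\beta S}\le4\vartheta z\,e^{-\kappa\beta\varepsilon^2}.\tag{3.6}$$
*In particular, $\mathbb P(\delta F\ne0)\le Ce^{-c\beta}$.*

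*Proof.* Let $U=U_\varepsilon$. Apply (3.3) to the measure proportional to $e^{-\beta U}$ on $E$ and sum over $f$. By (3.5), at least half of its mass lies in $\Box_\varepsilon$. Hence $\int_Ee^{-\beta U}\le2z$.

The function $U(m+F)-\kappa|m|^2$ is even and jointly convex on $E^\perp\times E$. Therefore $m\mapsto e^{\kappa\beta|m|^2}\int_{m+E}e^{-\beta U}$ is even and log-concave, and is largest at $0$. Thus
$$\int_{m+E}e^{-\beta U}\le2z\,e^{-\kappa\beta|m|^2},\tag{3.7}$$
which proves the first bound.

To sum (3.7), write $m=m'+m''$ with $m'\in\ker\delta$ and $m''\perp\ker\delta$. The cochain $q=\delta m$ is integral, and $|q|\le D|m''|$. It is supported in a fixed set of at most $DN$ cells. For given $q$, the vector $m'$ runs through a translate of $\mathcal L_0$. By Poisson summation, a Gaussian sum over a translate of a lattice is at most the sum over the lattice. Hence
$$\sum_{m\in\mathcal L}e^{-\kappa\beta|m|^2}\le\vartheta\Big(\sum_{k\in\mathbb Z}e^{-\kappa\beta k^2/D^2}\Big)^{DN}\le2\vartheta .$$
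Outside $\Box_{2\varepsilon}$ we have $S\ge U+\kappa\varepsilon^2$ by (3.1), and the second bound follows. Finally, on $\Gamma\cap\Box_{3\varepsilon}$ the integral cochain $\delta F$ has entries of modulus less than $1$, so it vanishes. ∎

We now take $K=K_a$ and attach a character to each monopole free field. The idea that small plaquette variables determine topological sectors is familiar from [20].

**Proposition 3.3.** *A monopole free field $u$ determines an element $\iota(u)\in\mathcal X_s$, $s\ge0$, with field strength*
$$\delta_1(\iota(u))=\rho+I(F-R\rho),\tag{3.8}$$
*where $\rho\in\mathrm{Harm}_{\mathbb Z}^{p+1}$ has the periods of $F$. It has a piecewise smooth representative whose holonomy on cellular cycles is $u$. Moreover, $\iota(u+v)=\iota(u)+[v]$ for every cocycle $v\in C^p(K_a;\mathbb T)$, where $[v]\in\mathcal F$.*

*Proof.* The cocycle $F\in\Gamma$ has integral periods, so $\rho$ exists. Choose a real cochain $A$ with $\delta A=F-R\rho$. Any character with field strength $\rho$ agrees with $u-A$ on cellular boundaries. On cellular cycles the two therefore differ by an element of $\mathcal F$. Thus exactly one $\hat u_0\in\mathcal B$ has field strength $\rho$ and agrees with $u-A$ on cellular cycles. Set
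$$\iota(u)=\hat u_0+j_2(IA).$$
Suppose that $A$ is changed by a cocycle with harmonic representative $\alpha$. Then $\hat u_0$ changes by $-j_2(\alpha)$, and $j_2(IA)$ changes by $j_2(\alpha)$, by (I1). So $\iota$ is well defined. The stated properties follow from the construction and (I1). ∎

We put $\iota(u)=0$ if $u$ has a monopole. The next result explains the restriction on $n$.

**Proposition 3.4.** *Let $n\ge p+2$. For admissible actions on $K_a$ and any $\beta>0$,*
$$\mathbb P(\delta F=0)\le\exp(-cNe^{-C\beta}).$$

*Proof.* Choose at least $cN$ disjoint closed $(p+2)$-cells. Consider one of them, with $k\ge3$ facets oriented as its boundary. Under Haar measure, the values of $\delta u$ on these facets are uniform subject to having sum zero in $\mathbb T$. With a fixed positive probability they are all close to $1/k$, and then $\delta F=1$ on the cell.

Changing $u$ on the $p$-faces of this cell changes $S$ by at most $C$. Conditionally on all other variables, the cell therefore carries a monopole with probability at least $ce^{-C\beta}$. Multiplying over the chosen cells proves the claim. ∎

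Thus the logarithm in (3.5) is necessary for Proposition 3.2. If $n\ge2p+2$, the scaling (2.2) gives $\beta\le1$, and monopoles occur with probability tending to one. This does not exclude a limit of a different kind with a renormalized coupling, as in [7].

## 4. The lattice functional integral at weak coupling

Let $K$ again be arbitrary, and assume (3.4) and (3.5). In each sector $m+E$, $m\in\mathcal L_0$, let $h$ be the element orthogonal to $E$ for $(\,,)_\beta$. These *background fields* form a lattice $\mathcal H$. Since $h$ and $m$ minimize the respective norms in the sector,

$$2\lambda\beta|m|^2\le\|h\|_\beta^2\le C\beta|m|^2 .\tag{4.1}$$

We call $h$ *moderate* if $\|h\|_\beta^2\le\beta^{3/4}$.

Let $\chi$ equal $1$ on $\Box_{2\varepsilon}$, vanish outside $\Box_{3\varepsilon}$, and be affine in $|F|_\infty$ in between. For $g\in E$ put $\sigma=\|g\|_\beta$ and
$$Z_h(t,g)=\int_{h+E}\chi(F)\,\Phi(F)\,dF,\qquad\Phi(F)=e^{t(g,F)_\beta-\beta S(F)} .$$
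We evaluate this integral for moderate $h$ in two cases:

* **(R)** $t=1$ and $\sigma\le1$;
* **(C)** $t=i$, the action is analytic, and $\sigma^4\le\beta$.

The reference measure is $\nu=z^{-1}e^{-\beta S}dF$ on $E\cap\Box_{4\varepsilon}$. By Lemma 3.1, applied with $4\varepsilon$, it satisfies (3.2) and (3.3).

### The non-quadratic part of the action

Let $\xi=h+vg$, with $v=1$ in case (R) and $v\in i[0,1]$ in case (C). Then
$$|\xi|^2\le2|h|^2+2|g|^2\le C\beta^{-1}(\|h\|_\beta^2+\sigma^2)\le C\beta^{-1/4}.\tag{4.2}$$
In particular, $|h|_\infty+|g|_\infty\le\varepsilon$. Put
$$V(F)=S(F)-\tfrac12F\cdot QF,\qquad Y(F)=\beta\big(V(F+\xi)-V(F)\big).$$
We claim that

$$\|Y\|_{L^2(\nu)}\le\frac C\beta\big(1+\|h\|_\beta^4+\sigma^4\big),\qquad\nu\big(e^{2|\operatorname{Re}Y|}\big)\le Ce^{\|h\|_\beta^2/4}.\tag{4.3}$$

Let $F_x$ be the restriction of $F$ to the cells of $S_x$, and let $V_x$ be $S_x$ minus its quadratic Taylor polynomial. Evenness gives $|\nabla^2V_x(F)|\le C|F_x|^2$. In the analytic case this also holds for complex $F$ with $|F|_\infty\le5\varepsilon$, by Cauchy's estimates. Split $Y=Y_1+Y_2$, where $Y_1=\beta\nabla V(F)\cdot\xi$.

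The function $Y_1$ is odd, so $\nu(Y_1)=0$. By locality,
$$|\nabla Y_1|^2\le C\beta^2\sum_x|F_x|^4|\xi_x|^2 .$$
Since $\nu(F_f^4)\le C\beta^{-2}$, the first inequality of (3.2) gives $\nu(|Y_1|^2)\le C|\xi|^2/\beta$.

On $\Box_{4\varepsilon}$ the function $\operatorname{Re}Y_1$ has Lipschitz constant at most $C\beta\varepsilon^2|\operatorname{Re}\xi|$, with $C$ independent of $\varepsilon$. In both cases $\beta|\operatorname{Re}\xi|^2\le C(1+\|h\|_\beta^2)$. The second inequality of (3.2) therefore yields
$$\nu\big(e^{4|\operatorname{Re}Y_1|}\big)\le2\exp\big(C_1\varepsilon^4(1+\|h\|_\beta^2)\big),$$
where $C_1=C_1(D,\Lambda,\lambda)$. Our last condition on $\varepsilon$ is $C_1\varepsilon^4\le\frac14$.

For $Y_2$, Taylor's formula gives
$$|Y_2|\le C\beta\sum_x(|F_x|^2+|\xi_x|^2)|\xi_x|^2\le C|\xi|^2X+C\beta|\xi|^4,$$
where $X$ is a convex combination of the variables $\beta F_f^2$. By (3.3) and convexity, $\nu(e^{cX})\le2$. Furthermore,
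$$\beta|\xi|^4\le C\beta^{-1}(\|h\|_\beta^4+\sigma^4)\le C+C\beta^{-1/4}\|h\|_\beta^2 .$$
With (4.2), these estimates prove the first bound in (4.3). They also give $\nu(e^{4|Y_2|})\le Ce^{\|h\|_\beta^2/4}$. The second bound in (4.3) follows by Cauchy–Schwarz.

### Translation to the trivial sector

**Proposition 4.1.** *For moderate $h$, in both cases (R) and (C),*
$$\Big|z^{-1}e^{-t^2\sigma^2/2}Z_h(t,g)-e^{-\|h\|_\beta^2/2}\Big|\le C\,\frac{1+\sigma^4}{\beta}\,e^{-\|h\|_\beta^2/4}.\tag{4.4}$$

*Proof.* Extend $(\,,)_\beta$ bilinearly. For $F\in E\cap\Box_{4\varepsilon}$, orthogonality of $h$ to $E$ gives
$$\Phi(F+\xi)=\exp\Big(-\beta S(F)+(t-v)(g,F)_\beta+\big(tv-\tfrac12v^2\big)\sigma^2-\tfrac12\|h\|_\beta^2-Y(F)\Big).\tag{4.5}$$
In case (R), translating the integration variable by $\xi=h+tg$ shows that
$$z^{-1}e^{-t^2\sigma^2/2}Z_h(t,g)=e^{-\|h\|_\beta^2/2}\,\nu\big(\chi(F+\operatorname{Re}\xi)\,e^{-Y}\big).\tag{4.6}$$

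In case (C), consider $\psi(y)=\int_E\chi(F+h)\Phi(F+h+iyg)\,dF$ for $0\le y\le1$. Holomorphy and integration by parts in the direction $g\in E$ give
$$\psi'(y)=-i\int_E(\partial_g\chi)(F+h)\,\Phi(F+h+iyg)\,dF .$$
Here $|\partial_g\chi|\le1$, and the integrand vanishes unless $\varepsilon\le|F|_\infty\le4\varepsilon$. This set has $\nu$-measure at most $e^{-c\beta}$, by (3.3) and (3.5). In the exponent of (4.5), the second term is now imaginary and the third is non-positive. Cauchy–Schwarz and (4.3) give
$$|\psi'(y)|\le Cz\,e^{-c\beta}e^{-3\|h\|_\beta^2/8}.$$
We have $\psi(0)=Z_h(i,g)$ and $\sigma^2\le\sqrt\beta$. Hence (4.6), with $\xi=h+ig$, holds up to an error $Ce^{-c\beta}e^{-\|h\|_\beta^2/4}$.

In both cases,
$$\big|\chi(F+\operatorname{Re}\xi)e^{-Y}-1\big|\le|Y|e^{|\operatorname{Re}Y|}+\mathbf 1_{\{|F|_\infty\ge\varepsilon\}} .$$
By (4.3), the $\nu$-integral of the right side is at most $C\beta^{-1}(1+\|h\|_\beta^4+\sigma^4)e^{\|h\|_\beta^2/8}$. This implies (4.4). ∎

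### Summation over the sectors

By (3.4) and (4.1), $\sum_he^{-\|h\|_\beta^2/4}\le\vartheta$, so (4.4) can be summed over moderate $h$. The omitted part of the measure $e^{-\beta S}dF$ lies outside $\Box_{2\varepsilon}$ or in a sector which is not moderate. By (3.4), (3.6) and (4.1), its mass is at most $Cz\exp(-c\beta^{3/4})$. This remains negligible after multiplication by $e^{\sigma^2/2}\le e^{\sqrt\beta/2}$. The Gaussian weights of the omitted sectors have sum at most $C\exp(-c\beta^{3/4})$ as well.

Taking $g=0$, we obtain
$$\mathcal Z=z\big(\Theta_\beta+O(\beta^{-1})\big),\qquad\Theta_\beta=\sum_{h\in\mathcal H}e^{-\|h\|_\beta^2/2}\ge1 .\tag{4.7}$$

Now let $\Psi$ be a real linear form on $\mathbb R^N$, and let $g\in E$ represent $\Psi|_E$ with respect to $(\,,)_\beta$. On $h+E$ we have $\Psi(F)=\Psi(h)+(g,F)_\beta$. Multiplying (4.4) by the phases $e^{i\Psi(h)}$, summing, and dividing by (4.7) gives the following result.

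**Theorem 4.2.** *For an admissible action satisfying (3.4) and (3.5),*
$$\sum_{h\in\mathcal H}\Big|\mathbb P(F\in h+E)-\Theta_\beta^{-1}e^{-\|h\|_\beta^2/2}\Big|\le\frac C\beta .$$
*If the action is analytic and $\sigma^4\le\beta$, then*
$$\mathbb E\,e^{i\Psi(F)}=e^{-\sigma^2/2}\Big(\frac1{\Theta_\beta}\sum_{h\in\mathcal H}e^{-\|h\|_\beta^2/2+i\Psi(h)}+O\Big(\frac{1+\sigma^4}{\beta}\Big)\Big).\tag{4.8}$$
*The constants do not depend on $N$.* ∎

The error in (4.8) is relative to the Gaussian factor. This is needed for Wilson operators, whose VEVs can be much smaller than $1/\beta$.

**Remark 4.3.** Suppose that another Boltzmann weight is at most $(1+e^{-c\beta})e^{-\beta S}$ everywhere and at least $e^{-\beta S}$ on $\Box_{2\varepsilon}$. By (3.6), the two probability measures differ by $O(e^{-c'\beta})$ in total variation. Theorem 4.2 and the results of sections 5 and 6 then hold for this weight too.

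This covers the Manton weight $\prod_fe^{-\beta F_f^2/2}$ and the Villain weight $\prod_f\sum_{k\in\mathbb Z}e^{-\beta(F_f-k)^2/2}$ on cubical lattices. Take $\varepsilon$ small and $S=\sum_fw(F_f)$, with $w$ smooth, even and periodic. Choose $w(y)=y^2/2$ near $0$, $cy^2\le w(y)\le y^2/2$ for $|y|\le\frac12$, and $w(y)\le y^2/4$ for $\frac14\le|y|\le\frac12$.

## 5. The continuum limit

From now on $n<2p+2$, and a consistent family of actions is given. Then $\beta\ge a^{-1}$ and $N\asymp a^{-n}$, so (3.5) holds for small $a$.

For an integrable $(p+1)$-form $\zeta$, define $P_a\zeta\in E$ by
$$(P_a\zeta,F)_\beta=\langle\zeta,IF\rangle\qquad(F\in E).$$
By (2.2), $\|P_a\zeta\|_\beta\le C\|\zeta\|$. Let $h_\rho\in\mathcal H$ be the background field with the periods of $\rho\in\mathrm{Harm}_{\mathbb Z}^{p+1}$.

**Lemma 5.1.** *For smooth $\omega$ and integrable $\zeta$,*
$$\|P_a\omega-RP\omega\|_\beta\le Ca[P\omega],\tag{5.1}$$
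$$|(P_a\zeta,P_a\omega)_\beta-\langle\zeta,P\omega\rangle|\le Ca\big(\|\zeta\|_{L^1}+\|P_a\zeta\|_\beta\big)\|\omega\|_{C^2}.\tag{5.2}$$
*Moreover,*
$$\|h_\rho-R\rho\|_\beta\le Ca\|\rho\|,\qquad\big|\|h_\rho\|_\beta^2-\|\rho\|^2\big|\le Ca\|\rho\|^2.\tag{5.3}$$

*Proof.* For $F\in E$ the form $IF$ is exact, so $\langle\omega,IF\rangle=\langle P\omega,IF\rangle$. Also $RP\omega\in E$. Applying (2.3) to $P\omega$ and $F=P_a\omega-RP\omega$ gives (5.1).

Next, $(P_a\zeta,RP\omega)_\beta=\langle\zeta,IRP\omega\rangle$. Thus (5.2) follows from (5.1), (I3) and the Schauder estimate $\|P\omega\|_{C^1}\le C\|\omega\|_{C^2}$.

Finally, $R\rho-h_\rho$ is the $(\,,)_\beta$-orthogonal projection of $R\rho$ to $E$. Since $\rho$ is orthogonal to exact forms, (2.3) bounds its norm by $Ca\|\rho\|$. The same estimate gives $\|R\rho\|_\beta^2=(1+O(a))\|\rho\|^2$, and (5.3) follows. ∎

We can now state the main result.

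**Theorem 5.2.** *Let $p<n<2p+2$ and $s>n/2$. For every consistent family of actions, the law of $\iota(u)$ converges weakly to $\mu$ on $\mathcal X_s$ as $a\to0$.*

*In particular, the probability of each class $c\in H^{p+1}(M;\mathbb Z)$ converges to (2.1). The ratio of the lattice partition function to the contribution of the trivial class converges to $\Theta\,|\mathrm{Tor}\,H^{p+1}(M;\mathbb Z)|$.*

*Proof.* By (5.3), $\Theta_\beta\to\Theta$. Fix $\rho$, and let $\mathbb P_\rho$ be $\mathbb P$ multiplied by $\chi(F)\mathbf 1_{\{F\in h_\rho+E\}}$. In this sector $\langle\omega,I(F-h_\rho)\rangle=(P_a\omega,F)_\beta$.

For smooth $\omega$ with $\|\omega\|\le c$, case (R) of Proposition 4.1 applies. With (4.7) and Lemma 5.1 it gives
$$\int e^{\langle\omega,I(F-h_\rho)\rangle}\,d\mathbb P_\rho\longrightarrow\Theta^{-1}e^{-\|\rho\|^2/2}\,e^{\|P\omega\|^2/2}.\tag{5.4}$$
It also bounds the left side uniformly in such $\omega$ and in small $a$. Consequently
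$$\int\langle\omega,I(F-h_\rho)\rangle^2\,d\mathbb P_\rho\le C\|\omega\|^2$$
for all smooth $\omega$.

Sum this inequality over an eigenbasis of the Laplacian. By Weyl's law, the second moment of $\|I(F-h_\rho)\|_{H^{-s'}}$ is bounded for $n/2<s'<s$. Rellich's theorem gives tightness in $H^{-s}$. By (5.4), each limit point is $\Theta^{-1}e^{-\|\rho\|^2/2}$ times the centred Gaussian measure with covariance $P$. This Gaussian measure is the law of $d\tau$ under $\mu$.

By (5.3), we may replace $I(F-h_\rho)$ with $I(F-R\rho)$. The limiting masses of the $\mathbb P_\rho$ sum to one, so no mass is lost on summing over $\rho$. In view of (3.8), the law of $\iota(u)$ converges after projection to $\mathcal X_s/\mathcal F$.

The lattice measure and the monopole free event are invariant under adding $\mathbb T$-valued cocycles. By Proposition 3.3, the law of $\iota(u)$ on this event is $\mathcal F$-invariant. So is $\mu$, and the complementary event has vanishing probability. We may therefore replace any bounded continuous observable by its average over the compact group $\mathcal F$. This average is bounded and continuous on $\mathcal X_s/\mathcal F$, which proves weak convergence on $\mathcal X_s$.

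The remaining assertions hold because $\delta_2$ is locally constant. ∎

The last limit in the theorem is the topological factor in the partition function (4.27) of [2].

## 6. The VEV of circle-valued observables

In this section the consistent family is assumed to be analytic.

### 6.1. Smooth homomorphisms

Consider a continuous homomorphism $\mathcal X_s\to U(1)$. If it is non-trivial on $\mathcal F$, invariance shows that its VEV is zero for $\mu$ and $O(e^{-c\beta})$ on the lattice. This is the selection rule of [2, Proposition 6.1]. The remaining smooth homomorphisms considered there have the form $e^{i\langle\omega,\delta_1(\hat u)\rangle}$.

**Proposition 6.1.** *For every smooth $(p+1)$-form $\omega$,*
$$\mathbb E\,e^{i\langle\omega,\delta_1(\iota(u))\rangle}=\frac{e^{-\|P\omega\|^2/2}}{\Theta}\sum_\rho e^{-\|\rho\|^2/2+i\langle\omega,\rho\rangle}+O(a).$$

*Proof.* The pairing of $\omega$ with (3.8) is linear in the cocycle $F$. Extend it to a linear form $\Psi$ on $\mathbb R^N$. Then $g=P_a\omega$, and Lemma 5.1 gives
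$$\sigma^2=\|P\omega\|^2+O(a),\qquad\Psi(h_\rho)=\langle\omega,\rho\rangle+O(a\|\rho\|).$$
Insert these relations and (5.3) into (4.8), and use $\beta^{-1}\le a$. Monopoles contribute $O(e^{-c\beta})$. ∎

### 6.2. Wilson operators in codimension two

Let $n=p+2$ and $p\ge1$. Let $\Sigma$ be a cellular $p$-cycle of some fixed $K_{a_0}$, regarded as a cycle of all finer complexes. Its Wilson operator is $W(\Sigma)=e^{2\pi i\,u(\Sigma)}$. Its current is defined by $\langle J_\Sigma,B\rangle=\int_\Sigma B$ and satisfies $d^*J_\Sigma=0$.

If $\Sigma=\sum_\gamma k_\gamma\gamma$ in terms of cells, put $\mathsf m(\Sigma)=\sum_\gamma k_\gamma^2\operatorname{Vol}(\gamma)$. For an embedded cycle this is its volume. Define the Coulomb field and the lattice self-energy by
$$\eta_\Sigma=dGJ_\Sigma,\qquad e_a(\Sigma)=\|P_a\eta_\Sigma\|_\beta^2 .$$
The self-energy depends only on the quadratic part of the action. Below, $\ell=\sqrt{\log(1/a)}$, and constants may depend on the cycles.

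We first record some estimates, which also show that $\eta=\eta_\Sigma$ is integrable. For $0<t\le1$, the $j$-th derivatives of the heat kernel on forms are bounded by $Ct^{-(n+j)/2}e^{-\operatorname{dist}^2/Ct}$ (see [21, Chapter 2]). Let $r$ be the distance to the support of $\Sigma$. Integration over $\Sigma$ gives
$$|\nabla^je^{-t\Delta}J_\Sigma|\le Ct^{-1-j/2}e^{-r^2/Ct}.\tag{6.1}$$
Since $e^{-t\Delta}\eta=\int_t^\infty de^{-t'\Delta}J_\Sigma\,dt'$, we obtain, for $0\le t\le1$,
$$|\nabla^je^{-t\Delta}\eta|\le C(r+\sqrt t)^{-1-j},\qquad|\eta-e^{-a^2\Delta}\eta|\le Cr^{-1}e^{-r^2/Ca^2}.\tag{6.2}$$

By (I2) and Cauchy–Schwarz,
$$\|P_a\zeta\|_\beta^2\le Ca^{-n}\sum_T\Big(\int_T|\zeta|\Big)^2,$$
where $T$ runs over the $n$-cells. In codimension two, $\int_Tr^{-1}\le C\int_T(r+a)^{-1}$ and $\operatorname{Vol}\{r<y\}\le Cy^2$. Therefore
$$\|P_a\zeta\|_\beta\le C\ell\quad\text{if }|\zeta|\le C/r,\qquad\|P_a(\eta-e^{-a^2\Delta}\eta)\|_\beta\le C.\tag{6.3}$$

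**Lemma 6.2.** *As $a\to0$,*
$$e_a(\Sigma)=\Big(\frac{\mathsf m(\Sigma)}{2\pi}+o(1)\Big)\log\frac1a .$$

*Proof.* The form $\eta'=e^{-a^2\Delta}\eta$ is smooth and exact. By (6.2), $\|\eta'\|\le C\ell$ and $a[\eta']\le C$. Using (6.3), (5.1) and (2.3) in turn, we find
$$e_a(\Sigma)=\|P_a\eta'\|_\beta^2+O(\ell)=\langle\eta',IR\eta'\rangle+O(\ell)=\|\eta'\|^2+O(\ell).$$
Because $d^*J_\Sigma=0$,
$$\|\eta'\|^2=\langle J_\Sigma,Ge^{-2a^2\Delta}J_\Sigma\rangle=\int_{2a^2}^1\langle J_\Sigma,e^{-t\Delta}J_\Sigma\rangle\,dt+O(1).$$
At an interior point of a cell $\gamma$, the leading heat kernel asymptotics show that $4\pi t\,e^{-t\Delta}J_\Sigma$ tends to $k_\gamma$ times the unit $p$-covector of $\gamma$. By (6.1) and dominated convergence, $4\pi t\langle J_\Sigma,e^{-t\Delta}J_\Sigma\rangle\to\mathsf m(\Sigma)$. Integrating in $t$ completes the proof. ∎

**Lemma 6.3.** *If $\Sigma_1$ and $\Sigma_2$ have disjoint supports, then*
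$$(P_a\eta_{\Sigma_1},P_a\eta_{\Sigma_2})_\beta\longrightarrow\langle J_{\Sigma_1},GJ_{\Sigma_2}\rangle .$$

*Proof.* Write $\eta_k=\eta_{\Sigma_k}$. Replacing $\eta_2$ by $e^{-t\Delta}\eta_2$ and letting $t\to0$ shows, by (6.2), that the proposed limit equals the absolutely convergent integral $\langle\eta_1,\eta_2\rangle$.

Put $b=a^{1/4}$. A smooth cutoff at distance $b$ from $\Sigma_k$ splits $\eta_k=\zeta_k+\omega_k$, where $\zeta_k$ is supported within $2b$ of $\Sigma_k$ and $\omega_k$ is smooth. By (6.2) and (6.3),
$$\|\zeta_k\|_{L^1}\le Cb,\qquad\|\omega_k\|_{C^2}\le Cb^{-3},\qquad\|P_a\zeta_k\|_\beta\le C\ell .$$
Since $a\ell b^{-3}\to0$ and $P\eta_1=\eta_1$, estimate (5.2) gives
$$(P_a\eta_1,P_a\omega_2)_\beta=\langle\eta_1,\omega_2\rangle+o(1)\longrightarrow\langle\eta_1,\eta_2\rangle .$$
Likewise, $(P_a\omega_1,P_a\zeta_2)_\beta=\langle\zeta_2,\eta_1-P\zeta_1\rangle+o(1)$. The kernel of $P$ is smooth off the diagonal, so $\eta_1-P\zeta_1$ is uniformly bounded near $\Sigma_2$. This term therefore tends to zero.

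It remains to prove $(g_1,g_2)_\beta\to0$ for $g_k=P_a\zeta_k$. For smooth $\omega$, (5.2) gives
$$|\langle\omega,Ig_k\rangle|=|(g_k,P_a\omega)_\beta|\le Cb\|\omega\|_{C^2}.$$
Hence $\|Ig_k\|_{H^{-n-2}}\le Cb$, while $\|Ig_k\|\le C\ell$. By interpolation and (I4), there are cochains $A_k$ with
$$g_k=\delta A_k,\qquad\|IA_k\|\le C\ell\,b^{1/(n+2)}.$$

Fix a smooth function $\varphi$ equal to $1$ near $\Sigma_1$ and to $0$ near $\Sigma_2$. Let it act on cochains by multiplication with its values at the barycentres. Locality of $\delta$ and $Q$, together with (I2), gives
$$\|\delta(\varphi A)-\varphi\,\delta A\|_\beta\le C\|IA\|,\qquad|(F,\varphi F')_\beta-(\varphi F,F')_\beta|\le Ca\|F\|_\beta\|F'\|_\beta .$$
For small $a$, the definition of $g_k$ and the location of the supports of $\zeta_k$ imply
$$(g_1,\delta(\varphi A_2))_\beta=(g_1,g_2)_\beta,\qquad(\delta(\varphi A_1),g_2)_\beta=0 .$$
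Subtract these identities and apply the two preceding bounds. The result is
$$|(g_1,g_2)_\beta|\le C\ell^2\big(a+b^{1/(n+2)}\big)\longrightarrow0 .\qquad∎$$

For $\Sigma=\partial\Sigma'$ define
$$\Theta(\Sigma)=\sum_{\rho\in\mathrm{Harm}^{p+1}_{\mathbb Z}}\exp\Big(-\tfrac12\|\rho\|^2+2\pi i\int_{\Sigma'}\rho\Big).$$
This number is independent of the integral chain $\Sigma'$, and it is positive by Poisson summation.

**Theorem 6.4.** *Let $n=p+2\ge3$, and let $\Sigma=\Sigma_1+\dots+\Sigma_q$ be a sum of cellular $p$-cycles with disjoint supports. If $[\Sigma]\ne0$ in $H_p(M;\mathbb Z)$, then $\mathbb E\,W(\Sigma)=0$. If $[\Sigma]=0$, then for every analytic consistent family of actions,*
$$\lim_{a\to0}\ \mathbb E\prod_{k=1}^q\Big(e^{2\pi^2e_a(\Sigma_k)}W(\Sigma_k)\Big)=\frac{\Theta(\Sigma)}{\Theta}\exp\Big(-4\pi^2\sum_{k<l}\langle J_{\Sigma_k},GJ_{\Sigma_l}\rangle\Big),\tag{6.4}$$
*and*
$$\mathbb E\,W(\Sigma)=a^{\pi\mathsf m(\Sigma)+o(1)}.\tag{6.5}$$

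*Proof.* If $[\Sigma]\ne0$, some $\mathbb T$-valued cocycle $v$ has $v(\Sigma)\neq0$. Invariance under $u\mapsto u+v$ forces the VEV to vanish.

Otherwise write $\Sigma=\partial\Sigma'$ with $\Sigma'$ a fixed cellular chain. Then $W(\Sigma)=e^{i\Psi(F)}$ with $\Psi(F)=2\pi F(\Sigma')$. The current $J_\Sigma$ is coexact, so
$$\langle\eta_\Sigma,dB\rangle=\int_\Sigma B\tag{6.6}$$
for smooth $B$.

This identity extends to $B=IA$. Indeed, a Whitney form is a finite sum of forms $\phi_0\,d\phi_1\wedge\dots\wedge d\phi_p$ with Lipschitz functions $\phi_j$. Approximate the $\phi_j$ uniformly by smooth functions whose gradients are bounded and converge almost everywhere. The left side of (6.6) converges because $\eta_\Sigma\in L^1$. The right side converges by weak continuity of Jacobian determinants on each cell [22, §8.2.4].

It follows that $F(\Sigma')=(P_a\eta_\Sigma,F)_\beta$ for $F\in E$. In Theorem 4.2 we therefore have
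$$g=2\pi P_a\eta_\Sigma,\qquad\sigma^2=4\pi^2e_a(\Sigma)\le C\ell^2 .$$
As $\beta=a^{-p}$, the error in (4.8) tends to zero. Since $h_\rho-R\rho\in E$, (5.3) also gives
$$h_\rho(\Sigma')=\int_{\Sigma'}\rho+O(a\ell\|\rho\|).$$
Thus
$$\mathbb E\,W(\Sigma)=e^{-2\pi^2e_a(\Sigma)}\Big(\frac{\Theta(\Sigma)}{\Theta}+o(1)\Big).$$
Expanding $e_a(\Sigma)$ bilinearly and applying Lemma 6.3 proves (6.4). The VEV is real because the action is even, and Lemma 6.2 gives (6.5). ∎

Formula (6.4) is the renormalized form of (1.1). The self-energies may depend on the mesh and on the quadratic part of the action. Their logarithmic coefficients and the limit (6.4) depend only on the Riemannian manifold and the cycles.
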